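# DISTANCES IN RANDOM BIPARTITE QUADRANGULATIONS OF HIGH GENUS

Claude

*Autonomous unpublished manuscript*

Marckert and Miermont found the limit laws of three statistics of large random bipartite planar maps: the radius, the distance between two random vertices, and the profile. We determine these three laws for uniform bipartite quadrangulations with $n$ faces whose genus is proportional to $n$. For an explicit $\kappa$, the distance between two random vertices is $\kappa^{-1}\log n$ and the radius is $2\kappa^{-1}\log n$, up to fluctuations of order one whose laws we identify. The profile converges, without rescaling, to a random translate of an explicit function.

We also show that the diameter is $3\kappa^{-1}\log n+O(\log\log n)$ in probability. This proves, for quadrangulations, the behavior that Budzinski, Chapuy and Louf conjectured for triangulations. The proofs rest on a sharp bound for the number of labeled one-face maps with a given profile, in terms of a functional whose ground states are solitons.

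## 1. Introduction, motivations and main results.

1.1. *Motivation.* A *map of genus $g$* is a connected multigraph drawn on the closed oriented surface of genus $g$ so that all faces are disks. Maps are considered up to orientation-preserving homeomorphism and are rooted at a corner. A *bipartite quadrangulation* is a map whose graph is bipartite and whose faces all have degree 4.

The metric study of random maps began with distances to a reference vertex. Chassaing and Schaeffer [9] obtained the limit laws of the radius and profile of planar quadrangulations. Marckert and Miermont [16] proved that these laws, and that of the distance between two random vertices, are shared by all regular critical bipartite Boltzmann maps. Convergence of the whole metric space came later, in the plane [13, 17] and in each fixed genus [1]. In all these results, distances are of order $n^{1/4}$.

Much less is known when the genus grows linearly with the size. Budzinski and Louf [4, 5] identified the local limits, which are hyperbolic; see [14] for triangulations with boundaries. Ray [18] showed that one-face maps have logarithmic diameter. For triangulations, Budzinski, Chapuy and Louf [3] proved that typical distances and the diameter lie between two constant multiples of $\log n$. They conjectured that both ratios to $\log n$ converge, the second limit being three times the first. We recall that Lions [15] has obtained the convergence of the first ratio for triangulations; we cite this preprint from memory. We know of no earlier determination of the radius or diameter constant, or of a limit law for distances, for triangulations or quadrangulations of high genus.

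Here we obtain the three limit laws of [16], and the diameter constant, for quadrangulations of high genus.

1.2. *The model.* Throughout, $g=g_n$ satisfies $g/n\to\theta\in(0,1/2)$. Let $Q_n$ be a uniform rooted bipartite quadrangulation of genus $g$ with $n$ faces. It has $n+2-2g$ vertices. Write $d$ for its graph distance, and let $\mathfrak r,\mathfrak r'$ be independent uniform vertices. The *radius*, the *profile* and the *mean distance* seen from $\mathfrak r$ are

$$\mathscr R_n=\max_u d(\mathfrak r,u),\qquad \mathscr I_n(k)=\frac{\#\{u:d(\mathfrak r,u)=k\}}{n+2-2g},\qquad \Theta_n=\sum_k k\,\mathscr I_n(k).$$

Define $\kappa=\kappa_n>0$ and $N=N_n$ by

$$1-\frac{2g}{n}=\frac{\kappa\,(1+2\cosh\kappa)}{(2+\cosh\kappa)\sinh\kappa},\qquad N=\frac{16\sinh^2\kappa\,\sinh^2(\kappa/2)}{2+\cosh\kappa}\;n. \tag{1}$$

The right-hand side of the first equation decreases from 1 to 0 (Section 3.2). Hence $\kappa$ is well defined and converges to some $\kappa_\infty\in(0,\infty)$.

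1.3. *The limiting objects.* For $y\in\mathbb R$, let

$$\phi(y)=\frac{\cosh(3\kappa/2)-\cosh(\kappa/2)}{\cosh(\kappa y)+\cosh(\kappa/2)},\qquad \pi(y)=\frac1{2\kappa}\log\bigl(1+\phi(y)\bigr).$$

For every real $\tau$, the sequence $(\pi(j-\tau))_{j\in\mathbb Z}$ is a probability distribution with mean $\tau$.

Let $E_0,E_1,E_2$ be standard exponential variables, $U_1$ uniform on $[-\frac12,\frac12]$ and $U_2$ uniform on $[-1,1]$, all independent. We write $\lfloor y\rceil=\lfloor y+\frac12\rfloor$. For integer-valued variables, $X_n\approx X_n'$ means that the total variation distance between their laws tends to 0.

1.4. *Main results.*

**Theorem 1.** *As $n\to\infty$:*

(i) *The radius satisfies*
$$\mathscr R_n\approx\Bigl\lfloor \frac1\kappa\log\frac{N^2}{E_1E_2}-3+U_1\Bigr\rceil .$$

(ii) *The distance between two uniform vertices satisfies*
$$d(\mathfrak r,\mathfrak r')\approx\Bigl\lfloor \frac1\kappa\log\frac{N E_0}{E_1E_2}-1+U_1+U_2\Bigr\rceil .$$

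(iii) *The profile satisfies $\sum_{k\in\mathbb Z}|\mathscr I_n(k)-\pi(k-\Theta_n)|\to0$ in probability, and*
$$\Theta_n-\frac{\log N}{\kappa}\ \xrightarrow{(d)}\ -\frac{\log E_1}{\kappa_\infty}-1+U_1 .$$

**Theorem 2.** *For every $\varepsilon>0$ there is $K<\infty$ such that, for all large $n$, with probability at least $1-\varepsilon$,*

$$\frac{3\log n}{\kappa}-K\ \le\ \operatorname{diam}Q_n\ \le\ \frac{3\log n+\log\log n}{\kappa}+K .$$

In particular, the typical distance, the radius and the diameter, divided by $\log n$, converge in probability to $1/\kappa_\infty$, $2/\kappa_\infty$ and $3/\kappa_\infty$.

1.5. *Two illustrating examples.* When $\theta$ is small, (1) gives $\kappa\sim(90g/n)^{1/4}$ and $N\sim120g$. The typical distance is then about $(n/90g)^{1/4}\log g$. The planar exponent $1/4$ reappears, applied to the number of faces per handle.

When $\theta$ is close to $1/2$, we have $1-2g/n\sim4\kappa e^{-\kappa}$. The mean degree is then about $e^\kappa/\kappa$, and the profile is carried essentially by two or three consecutive distances.

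1.6. *Comments and organization of the paper.* The ratios $1:2:3$ also occur in Janson's theorem on the complete graph with exponential lengths [12]. The mechanism is the one anticipated in [3]: the diameter is realized by the tips of two long tentacles.

Our results have three limitations. We treat quadrangulations only, so the conjecture of [3] for triangulations is not proved here. We do not treat $g=o(n)$. Finally, we do not remove the term $\log\log n$ from Theorem 2.

Several ideas come from elsewhere. Viewing a map of positive genus as a labeled tree weighted by coincidences of labels goes back to [6, 7]. The function $1+\phi$ is the solution found in [2] for the planar two-point recursion, with the opposite sign of the integration constant. That large genus should be governed by a nontrivial critical point of an action is a classical physical heuristic; see [11]. Our variational argument uses the Nehari manifold method [19].

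Section 2 recalls the encodings. Section 3 states a limit theorem for labels and deduces Theorem 1 from it. That limit theorem is proved in Sections 4 and 5, and Theorem 2 in Section 6. The letters $c,C$ denote positive constants that depend only on $\theta$ and may change from line to line, and $n$ is always large.

## 2. Pushing quadrangulations to decorated trees.

2.1. *Labeled one-face maps.* A *labeling* of a rooted map is an integer-valued function $\ell$ on its vertices that vanishes at the root and changes by at most 1 along each edge. Let $\mathcal U_{n,g}$ be the set of labeled one-face maps of genus $g$ with $n$ edges. They have $n+1-2g$ vertices.

**Proposition 3** (Chapuy, Marcus and Schaeffer [8]). *There is a two-to-one map from rooted bipartite quadrangulations of genus $g$ with $n$ faces and a marked vertex $\mathfrak r$ onto $\mathcal U_{n,g}$. The graph of the quadrangulation is recovered from its image as follows. Add the vertex $\mathfrak r$, and join each corner to its* successor, *which is the next corner along the contour whose label is smaller by one, or $\mathfrak r$ if there is none. For $u\neq\mathfrak r$,*

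$$d(\mathfrak r,u)=\ell(u)-\min\ell+1. \tag{2}$$

2.2. *Decorated trees.* A *decorated tree* of genus $g$ with $n$ edges is a labeled plane tree with $n$ edges, together with a permutation of its vertices that preserves labels and has $n+1-2g$ cycles, all of odd length. Merging the vertices of each cycle gives a labeled graph.

Chapuy, Féray and Fusy [7] give a graph-preserving bijection between $2^{n+1}$ copies of the set of one-face maps and plane trees carrying such a permutation with a sign on each cycle. Summing over signs and labelings gives the following.

**Proposition 4.** *There are $4^g\,\#\mathcal U_{n,g}$ decorated trees of genus $g$ with $n$ edges. Up to adding a constant to all labels, the labeled graph of a uniform decorated tree has the same law as that of a uniform element of $\mathcal U_{n,g}$.*

For a decorated tree and $|j-k|\le1$, let $e_{jk}$ be the number of edges from a parent labeled $j$ to a child labeled $k$. Put

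$$m_j=\mathbb 1_{\{j=0\}}+\sum_i e_{ij},\qquad f_j=\sum_k e_{jk},\qquad h_j=m_j+f_j .$$

Thus *level* $j$ carries $m_j$ vertices and $h_j-\mathbb 1_{\{j=0\}}$ corners. Let $v_j$ be the number of cycles with label $j$, which is the number of vertices with label $j$ in the merged graph.

2.3. *Counting labeled trees.* We use the multitype total progeny formula [10] in the following form. Let $I\ni0$ be an interval of integers. Consider labeled plane forests with $a$ roots, all labeled 0, in which vertices with labels outside $I$ have no children. Put $m_j=a\mathbb 1_{\{j=0\}}+\sum_{i\in I}e_{ij}$ and $h_j=m_j+f_j$. The number of such forests with given counts $(e_{jk})_{j\in I}$ is

$$a\prod_{j}\frac{(h_j-1)!}{m_j!\,\prod_k e_{jk}!}\ \prod_{j>0}e_{j-1,j}\prod_{j<0}e_{j+1,j}, \tag{3}$$

where the products run over the levels $j\in I$ with $m_j\ge1$.

Now set

$$x=e^{-\kappa},\qquad \rho=\frac1{1+2\cosh\kappa},\qquad R=1+3\rho,\qquad z=\frac{\rho}{R^2}.$$

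Let $\mathsf P$ be the law of the labeled Galton–Watson tree in which the label increments from a vertex to its children form any given word of length $f$ in $\{-1,0,1\}$ with probability $R^{-1}(zR)^f$. A vertex has on average $\rho$ children with each increment, and $3\rho<1$. So the tree is subcritical, and its size has an exponential moment. A labeled tree with $n'$ edges has probability

$$z^{n'}/R=\prod_jR^{-m_j}(zR)^{f_j}. \tag{4}$$

The formula of Bouttier, Di Francesco and Guitter [2] states that, for $k\ge0$,

$$\psi(k):=\mathsf P(\max\ell\ge k)=\frac{x^k(1-x)(1-x^2)}{(1-x^{k+1})(1-x^{k+2})}. \tag{5}$$

## 3. A limit theorem for the labels.

3.1. *The limit theorem.* Let $\mathbb P$ be the law of a uniform decorated tree of genus $g$ with $n$ edges. Let $\bar\ell=\sum_jjv_j/(n+1-2g)$ be its mean label. Put $X_-=\kappa^{-1}\log(N/E_1)$ and $X_+=\kappa^{-1}\log(N/E_2)$.

**Theorem 5.** *There is a real function $\tau_n$ of the decorated tree with the following properties under $\mathbb P$.*

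(a) *Both $\sum_j|v_j/(n+1-2g)-\pi(j-\tau_n)|$ and $\bar\ell-\tau_n$ tend to 0 in probability.*

(b) *The total variation distance between the conditional law of $(\max\ell,-\min\ell)$ given $\tau_n$ and the law of*
$$\bigl(\lfloor X_++\tau-\tfrac32\rfloor,\ \lfloor X_--\tau-\tfrac32\rfloor\bigr),\quad\text{evaluated at }\tau=\tau_n,$$
*tends to 0 in probability.*

(c) *The law of $\tau_n$ modulo 1 converges to the uniform law.*

(d) *For every integer $D\ge1$, $\ \mathbb P(\max\ell-\min\ell+1\ge D)\le CDn^2x^D+Cn^{-9}$.*

3.2. *Computation of the constants.* Write $\gamma=\cosh\kappa$ and $P=2\gamma^3+2\gamma^2+2\gamma+3$. The logarithmic derivative of the right-hand side of the first equation in (1) is $1/\kappa-1/\Psi$, where $\Psi=(2\gamma^2+5\gamma+2)\sinh\kappa/P$. One computes

$$1-\Psi'=(\gamma-1)^2(4\gamma^4+22\gamma^3+48\gamma^2+50\gamma+20)/P^2>0 .$$

Hence $\Psi<\kappa$, which gives the monotonicity claimed in Section 1.2.

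Let $\phi^\tau=(\phi(j-\tau))_{j\in\mathbb Z}$ and $(Ar)_j=r_{j-1}+r_j+r_{j+1}$. From the identity

$$\phi(y)=\sinh\kappa\,\bigl[\tanh\tfrac\kappa2(y+\tfrac12)-\tanh\tfrac\kappa2(y-\tfrac12)\bigr]$$

we obtain, by telescoping,

$$\frac{\phi^\tau_j}{1+\phi^\tau_j}=\rho\,(A\phi^\tau)_j,\qquad \sum_j\phi_j^\tau=2\sinh\kappa . \tag{6}$$

We call the sequences $\phi^\tau$ *solitons*. Their tails are given by

$$\phi(y)=4\sinh\kappa\,\sinh(\kappa/2)\,x^{|y|}\bigl(1+O(x^{|y|})\bigr). \tag{7}$$

Let $Y=\kappa^{-1}\log(E_0/E_2)+U_2$. Since $\log(E_0/E_2)$ is logistic,

$$\kappa\bigl(2\Pr(Y\le y)-1\bigr)=\log\frac{\cosh\frac\kappa2(y+1)}{\cosh\frac\kappa2(y-1)} .$$

Taking the increment between $y-\frac12$ and $y+\frac12$ gives

$$\pi(j-\tau)=\Pr(\lfloor\tau+Y\rceil=j). \tag{8}$$

This law has mean $\tau$, because $Y$ is centered and $U_2$ is uniform on an interval of integer length.

For $t>0$ and a nonnegative sequence $r$, define

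$$\bar h_j=tRr_j,\qquad \bar e_{jk}=t\rho\,r_j\Bigl(1+\frac{r_k}2\Bigr),\qquad y_j=\frac{r_j}{2+r_j},\qquad \bar v_j=t\log(1+r_j)=2t\operatorname{artanh}y_j . \tag{9}$$

Let $t_*=n/(R\sinh\kappa)$. We write $h^\tau_j,e^\tau_{jk},v^\tau_j$ for the quantities (9) at $t=t_*$ and $r=\phi^\tau$. By (6),

$$m_j^\tau:=\sum_ie^\tau_{ij}=\frac{t_*}2\Bigl(\phi_j^\tau+\frac{\phi_j^\tau}{1+\phi^\tau_j}\Bigr)=\frac{2t_*y_j}{1-y_j^2}.$$

Equations (6), (8) and (1) then give

$$\sum_jh_j^\tau=2n,\qquad\sum_jm_j^\tau=n,\qquad\sum_jv_j^\tau=2\kappa t_*=n-2g . \tag{10}$$

3.3. *Proof of Theorem 1.* By Propositions 3 and 4, we may compute under $\mathbb P$. We have $\mathscr R_n=\max\ell-\min\ell+1$. By (a) and (d), $\Theta_n=\tau_n+1-\min\ell+o(1)$ in probability. The first assertion of (iii) follows from (a) and (2).

By (b), we may replace $\tau_n+1-\min\ell$ by

$$\Theta^\tau=\tau+1+\lfloor X_--\tau-\tfrac32\rfloor,\qquad\tau=\tau_n,$$

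and the radius by $\lfloor\Theta^\tau+X_+-2\rceil$. Given the decorated tree, the label of a uniform vertex has law proportional to $(v_j)$. So, by (a) and (8), we may replace $d(\mathfrak r,\mathfrak r')$ by $\lfloor\Theta^\tau+Y\rceil$.

The laws of these two integers are 1-periodic functions of $\tau$, Lipschitz for total variation uniformly in $n$. The same holds for the expectation of a bounded Lipschitz function of $\Theta^\tau-\kappa^{-1}\log N$. By (c), we may therefore take $\tau$ uniform on $[0,1]$ and independent of the other variables. The fractional part of $X_--\tau-\frac32$ is then uniform and independent of $X_-$. Thus $\Theta^\tau$ is distributed as $X_--1+U_1$, and the three statements follow. $\square$

## 4. Convergence of the profile.

4.1. *A variational problem.* For nonnegative $r\in\ell^2(\mathbb Z)$, define

$$\mathcal E(r)=\sum_j\bigl(r_j-\log(1+r_j)\bigr)-\frac\rho2\langle r,Ar\rangle,\qquad \mathcal G(r)=\langle r,(I-\rho A)r\rangle-\sum_j\frac{r_j^3}{1+r_j}.$$

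Then $\mathcal G(r)=\langle\nabla\mathcal E(r),r\rangle$. By (6), the solitons are critical points of $\mathcal E$. By (6) and (10), they all have the same value

$$\mathcal E_*=\mathcal E(\phi^\tau)=\sum_j(m_j^\tau-v_j^\tau)/t_*=2g/t_*=R\sinh\kappa-2\kappa .$$

For $r\ne0$, the function $s\mapsto s^{-2}\mathcal G(sr)$ decreases strictly from a positive value to $-\rho\langle r,Ar\rangle<0$. Hence $s\mapsto\mathcal E(sr)$ increases up to a unique $s(r)>0$ and decreases afterwards. Let $\mathcal N=\{r\neq0:\mathcal G(r)=0\}$, so that $s(r)r\in\mathcal N$. On $\mathcal N$ we have

$$(1-3\rho)\|r\|_2^2\le\|r\|_3^3,\qquad\text{and hence}\qquad\|r\|_\infty\ge1-3\rho. \tag{11}$$

**Proposition 6.** *Uniformly for $\kappa$ in a compact subset of $(0,\infty)$, every $r\in\mathcal N$ satisfies*

$$\mathcal E(r)\ge\mathcal E_*+c\min\Bigl(1,\ \inf_\tau\|r-\phi^\tau\|_2^2\Bigr).$$

*Proof. Step 1: compactness.* We have $\mathcal E-\mathcal G/2=\Omega$, where $\Omega(r)=\sum_j\omega(r_j)$ with $\omega(0)=0$ and $\omega'(u)=u^2/(2(1+u)^2)$. Let $\mathcal E_0=\inf_{\mathcal N}\Omega$, which is positive by (11). If $r\ne0$ and $\mathcal G(r)\le0$, then $s(r)\le1$. In that case $\Omega(r)\ge\mathcal E_0$, with equality only if $r\in\mathcal N$.

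Let $r^k\in\mathcal N$ satisfy $\Omega(r^k)\to\mathcal E_0$. This sequence is bounded in $\ell^\infty$, hence in $\ell^3$, and hence in $\ell^2$ by (11). After integer shifts and extraction, it converges pointwise to some $r\ne0$, again by (11). Choose $K_k\to\infty$ so slowly that $r^k\mathbb 1_{[-K_k,K_k]}\to r$ in $\ell^2$, and let $w^k$ be the remaining part of $r^k$. Then

$$\mathcal G(r)+\mathcal G(w^k)\to0,\qquad \Omega(r)+\Omega(w^k)\to\mathcal E_0 .$$

If $\mathcal G(r)>0$, then $\Omega(w^k)\ge\mathcal E_0$ for large $k$, which contradicts $\Omega(r)>0$. So $\mathcal G(r)\le0$. It follows that $r$ belongs to $\mathcal N$ and is a minimizer, and that $\Omega(w^k)\to0$. Then $\|w^k\|_3\to0$, and $\mathcal G(w^k)\to0$ gives $\|w^k\|_2\to0$. Thus $r^k\to r$ in $\ell^2$.

The same argument applies when $r^k$ lies in the set $\mathcal N$ of a parameter $\kappa_k\to\kappa$.

*Step 2: the minimizers.* A minimizer $r$ also minimizes $r\mapsto\mathcal E(s(r)r)$, and $s(\cdot)$ is smooth by the implicit function theorem. Hence

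$$\partial_j\mathcal E(r)=\frac{r_j}{1+r_j}-\rho(Ar)_j\ge0,$$

with equality when $r_j>0$. If some $r_j$ vanished, so would its neighbors, and then all of $r$. So $r$ is positive and solves the first equation in (6).

Take $J$ large and $\tau<J$ such that $\phi^\tau_J=r_J$. The difference $w=r-\phi^\tau$ tends to 0, vanishes at $J$, and solves

$$\frac{w_j}{(1+r_j)(1+\phi^\tau_j)}=\rho(Aw)_j.$$

For $j>J$, the coefficient on the left exceeds $3\rho$. Evaluating at a maximum of $|w|$ shows that $w=0$ on $[J,\infty)$. The recursion then gives $w=0$ everywhere. Thus $\mathcal E_0=\mathcal E_*$, and the minimizers are exactly the solitons.

*Step 3: stability.* Suppose the proposition fails along a sequence $(\kappa_k,r^k)$. By Steps 1 and 2, after shifts and extraction we have $\kappa_k\to\kappa$ and

$$r^k=\phi^{\tau_k}+\delta_kw^k,\qquad\tau_k\to\tau,\quad\delta_k\to0,\quad\|w^k\|_2=1,\quad w^k\perp\partial_\tau\phi^{\tau_k},$$

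with $\mathcal E(r^k)-\mathcal E_*=o(\delta_k^2)$. Write $\phi=\phi^\tau$, and let $H=\operatorname{diag}((1+\phi_j)^{-2})-\rho A$ be the Hessian of $\mathcal E$ at $\phi$. Taylor expansions of $\mathcal E(r^k)$ and of $\mathcal G(r^k)=0$ give

$$\langle w^k,Hw^k\rangle\to0,\qquad\langle w^k,H\phi\rangle\to0 .$$

By (6), $\langle\phi,H\phi\rangle=-\sum_j\phi_j^3(1+\phi_j)^{-2}<0$. Define a self-adjoint operator $H'$ by

$$\langle w,H'w\rangle=\langle w,Hw\rangle-\frac{\langle w,H\phi\rangle^2}{\langle\phi,H\phi\rangle}.$$

For finitely supported $w$, we have $\max_s\mathcal E(s(\phi+\epsilon w))=\mathcal E_*+\frac{\epsilon^2}2\langle w,H'w\rangle+o(\epsilon^2)$. Since $\phi$ is a minimizer, $H'\ge0$. Therefore $H'w^k\to0$.

The operator $H'$ is a compact perturbation of the invertible operator $I-\rho A$. So a subsequence of $(w^k)$ converges in norm to a unit vector $w$. This vector satisfies $H'w=0$ and $w\perp H\phi$, hence $Hw=0$. The Wronskian of two solutions of $Hw=0$ is constant, so the kernel of $H$ in $\ell^2$ has dimension at most one. It contains $\partial_\tau\phi^\tau\neq0$, which is orthogonal to $w$. This is a contradiction. $\square$

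4.2. *Counting decorated trees with a given profile.* Let $D(a|b)=a\log(a/b)-a+b$, and recall that

$$\frac{(a-b)^2}{2\max(a,b)}\le D(a|b)\le\frac{(a-b)^2}b.$$

Consider a decorated tree and a finite set $S$ of occupied levels. Take $t>0$ and a nonnegative sequence $r$ with support $S$. With the notation (9), put

$$\mathcal S=\sum_{j\in S}\Bigl(h_j\log h_j-\sum_ke_{jk}\log e_{jk}-m_j+f_j\log(zR)-m_j\log(2tRy_j)+\bar v_j\Bigr).$$

The following identity links the counting problem to $\mathcal E$.

**Lemma 7.** *We have*

$$\mathcal S=-t\,\mathcal E(r)+\sum_{j\in S}D(h_j|\bar h_j)-\sum_{j\in S}\sum_kD(e_{jk}|\bar e_{jk})+\sum_{k\in S}\Bigl(m_k-\sum_{j\in S}e_{jk}\Bigr)\log\Bigl(1+\frac{r_k}2\Bigr).$$

*Proof.* Apply $a\log a=a\log b+a-b+D(a|b)$ to the pairs $(h_j,\bar h_j)$ and $(e_{jk},\bar e_{jk})$. Note that

$$\bar e_{jk}=\bar h_j\,zR\,(1+r_k/2),\qquad 2tRy_j=\bar h_j/(1+r_j/2).$$

Since $h_j=m_j+f_j$, the terms in $\log\bar h_j$, the terms in $\log(zR)$ and the linear terms in the counts all cancel. The terms in $\log(1+r_k/2)$ give the last sum. What remains besides the $D$ terms is

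$$\sum_j\Bigl(-\bar h_j+\sum_k\bar e_{jk}+\bar v_j\Bigr)=t\sum_j\Bigl(-r_j+\frac\rho2r_j(Ar)_j+\log(1+r_j)\Bigr)=-t\,\mathcal E(r).\qquad\square$$

We need two facts about permutations. First, every decorated tree of genus $g$ satisfies

$$4^{-g}=t^{2g}\prod_j(2t)^{v_j-m_j}. \tag{12}$$

Second, let $b_m=\sum_\sigma(2t)^{\#\text{cycles}(\sigma)-m}$, where $\sigma$ ranges over the permutations of $m$ points with odd cycles. The last point is either fixed, or followed in its cycle by two points that can be removed. So $b_{m+1}=b_m+m(m-1)b_{m-1}/(4t^2)$, and therefore

$$b_m\le\exp\bigl(m^3/(12t^2)\bigr). \tag{13}$$

Let $Z=t_*^{2g}e^{-2g}$. In the next lemma, the parameters $z$, $t_*$ and $Z$ remain those attached to $(n,g)$.

**Lemma 8.** *Let $n'\le Cn$, and let $S$ be a finite set of levels. Let $\mathcal B$ be a set of decorated trees of genus $g$ with $n'$ edges that share the values of $m_j\ge1$, $v_j$ and $e_{jk}$ for $j\in S$. Suppose that they all satisfy*

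$$\frac1n\sum_{j\notin S,\ k\in S,\ |j-k|=1}h_jh_k+\frac1{n^2}\sum_{j\notin S}h_j^3\le\eta .$$

*Define*

$$\delta=\inf_\tau\max_j\Bigl(|h_j\mathbb 1_S(j)-h_j^\tau|+\mathbb 1_S(j)\Bigl(|v_j-v_j^\tau|+\sum_k|e_{jk}-e^\tau_{jk}|\Bigr)\Bigr).$$

*Then*

$$4^{-g}z^{n'}\#\mathcal B\le Z\exp\bigl(-c\,\delta^2/n+C\eta+C(1+\#S)\log n\bigr).$$

*Proof.* Take $t\in[t_*/10,Cn]$ and $r=h\mathbb 1_S/(tR)$, so that $\bar h_j=h_j$ on $S$.

We first count trees. Modify $\mathsf P$ so that a vertex with label $j\in S$ has children with labels $k_1,\dots,k_f$ with probability $\frac{m_j}{h_j}\prod_i\frac{e_{jk_i}}{h_j}$. All labeled trees occurring in $\mathcal B$ have the same probability under this law. By (4), their number multiplied by $z^{n'}$ is at most

$$R\prod_{j\in S}\frac{h_j^{h_j}}{m_j^{m_j}\prod_ke_{jk}^{e_{jk}}}\,R^{-m_j}(zR)^{f_j}.$$

Next we count permutations, with the weights in (12). By (13), the levels outside $S$ contribute at most $e^{C\eta}$. The number of permutations of $m$ points with $v$ cycles, all odd, is $m!\,[y^m](\operatorname{artanh}y)^v/v!$. So a level $j\in S$ contributes at most

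$$m_j!\,(2ty_j)^{-m_j}\frac{\bar v_j^{\,v_j}}{v_j!}\le3m_j\,(m_j/e)^{m_j}(2ty_j)^{-m_j}\,e^{\bar v_j-D(v_j|\bar v_j)}.$$

Multiplying these bounds produces $e^{\mathcal S}$. The last sum in Lemma 7 is at most $C(1+\eta)$. Hence

$$4^{-g}z^{n'}\#\mathcal B\le t^{2g}\exp\Bigl(-t\,\mathcal E(r)-\sum_{j\in S}\Bigl[D(v_j|\bar v_j)+\sum_kD(e_{jk}|\bar e_{jk})\Bigr]+C\eta+C(1+\#S)\log n\Bigr).$$

It remains to choose $t$. Let $t_0$ be such that $h\mathbb 1_S/(t_0R)\in\mathcal N$, with $t_0=0$ if $S$ is empty. By (11), $t_0\le Cn$.

If $t_0<t_*/10$, take $t=t_*/10$. Then $\mathcal E(r)\ge0$ and $t^{2g}=Z(e/10)^{2g}\le Ze^{-cn}$. This is enough, because $\delta\le Cn$.

Otherwise take $t=t_0$. Since $\mathcal E_*=2g/t_*$,

$$t^{2g}e^{-t\mathcal E_*}=Z\exp\Bigl(-2g\Bigl(\frac t{t_*}-1-\log\frac t{t_*}\Bigr)\Bigr)\le Ze^{-cn(t/t_*-1)^2}.$$

Proposition 6 provides a further factor $\exp(-cn\min(1,\inf_\tau\|r-\phi^\tau\|_2^2))$. The quantities (9), divided by $n$, are Lipschitz functions of the bounded variables $t/t_*$ and $r_j$. Combining these two factors with the lower bound on $D$ gives $e^{-c\delta^2/n}$. $\square$

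**Lemma 9.** *We have $z^n\,\#\mathcal U_{n,g}\ge Z\exp(-Cn^{1/5})$.*

*Proof.* Take $\tau=0$ and let $S=\{j:h^0_j\ge n^{1/5}\}$, an interval of $O(\log n)$ levels. Let $t=t_*$ and $r=\phi^0\mathbb 1_S$. By (7), $t\,\mathcal E(r)=2g+O(1)$.

Put $e_{jk}=\lceil\bar e_{jk}\rceil$ for $j,k\in S$, and $e_{jk}=0$ otherwise. By (10), we can change $e_{00}$ by $O(n^{1/5})$ so that the total is $n$.

For odd $k$, let $\bar v_{j,k}=2ty_j^k/k$. Then $\sum_k\bar v_{j,k}=v_j^0$ and $\sum_kk\,\bar v_{j,k}=m_j^0$ for $j\in S$. For odd $k\ge3$, prescribe $v_{j,k}=\lfloor\bar v_{j,k}\rfloor$ cycles of length $k$ at level $j$. By (10), we can change $v_{0,3}$ by $O(\log^3n)$ so that $\sum(k-1)v_{j,k}=2g$. The remaining $v_{j,1}$ vertices of level $j$ are fixed points.

At the two end levels of $S$ there are no longer cycles, and $v_{j,1}=m_j=O(n^{1/5})$. At the other levels, $v_{j,1}=\bar v_{j,1}+O(\log^2n)$, with an error $O(n^{1/5})$ when $j=0$. All these numbers are therefore positive. The sum of all the terms $D(e_{jk}|\bar e_{jk})$ and $D(v_{j,k}|\bar v_{j,k})$ is $O(n^{1/5})$.

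By (3), (4) and (12), the decorated trees with these data contribute to $z^n\#\mathcal U_{n,g}$ at least

$$t^{2g}\prod_{j\in S}\frac{(h_j-1)!}{\prod_ke_{jk}!}\,(zR)^{f_j}(2tRy_j)^{-m_j}\prod_{k\text{ odd}}\frac{\bar v_{j,k}^{\,v_{j,k}}}{v_{j,k}!}.$$

By Stirling's formula, this is at least $t^{2g}\exp(\mathcal S-Cn^{1/5})$. Lemma 7 gives $\mathcal S\ge-2g-Cn^{1/5}$. $\square$

4.3. *The law of large numbers.* Define

$$\Delta=\inf_\tau\sum_j\Bigl(|h_j-h^\tau_j|+|v_j-v_j^\tau|+\sum_k|e_{jk}-e_{jk}^\tau|\Bigr).$$

**Proposition 10.** (i) *For $n'\le Cn$, we have $z^{n'}\#\mathcal U_{n',g}\le Z\exp(C\sqrt n\log n)$.*

(ii) *We have $\mathbb P(\Delta\ge n^{0.63})\le\exp(-n^{c})$.*

*Proof.* Group the decorated trees according to the set $S=\{j:h_j>\sqrt n\}$ and the data on $S$. There are at most $\exp(C\sqrt n\log n)$ groups, and Lemma 8 applies to each with $\eta=C\sqrt n$. This proves (i). Together with Lemma 9, it also shows that $\delta\le n^{3/4}\log n$ outside an event of probability $\exp(-n^c)$.

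When $n'=n$, and for any choice of $S$, we claim that

$$\Delta\le C(1+\delta)\log n. \tag{14}$$

Indeed, take a nearly optimal $\tau$ in the definition of $\delta$, and let $I=\{j:|j-\tau|\le\kappa^{-1}\log n\}$. By (7) and (10), $\sum_{j\in I}h_j^\tau=2n-O(1)$, whereas $\sum_jh_j=2n+1$. So the levels outside $S\cap I$ have total $h$-mass $O((1+\delta)\log n)$. Since $v_j$ and $e_{jk}$ are at most $h_j$, this proves (14).

We may thus assume that the $h$-mass outside some interval $I$ of length $O(\log n)$ is at most $Cn^{3/4}\log^2n$. By the pigeonhole principle, there is an interval of length $O(n^{1/4})$, extending $I$ strictly on both sides, whose two outer neighbors satisfy $h_j\le Cn^{1/2}\log^2n$. Let $S$ now be the set of occupied levels in this interval, and group the trees again.

There are at most $\exp(Cn^{1/4}\log n)$ groups, and Lemma 8 applies with $\eta=Cn^{1/4}\log^6n$. Using Lemma 9 again, $\delta\le n^{5/8}\log^4n$ outside an event of probability $\exp(-n^c)$. By (14), this gives (ii). $\square$

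## 5. Convergence of the extreme labels.

5.1. *Conditioned sums.* Let $\omega_1,\omega_2,\dots$ be i.i.d. random objects with a statistic $\xi(\omega)\in\mathbb Z^p$, where $p\in\{1,2\}$. Let $\Sigma_a=\sum_{i\le a}\xi(\omega_i)$. We assume that $Ee^{c|\xi|}\le C$, and that $\xi$ gives mass at least $c$ to some point and to each of its translates by the $p$ basis vectors.

**Lemma 11.** *Fix $\epsilon>0$ and $k\ge1$. As $a\to\infty$, uniformly in the law, in the event $F$, and in $s\in\mathbb Z^p$ with $|s-aE\xi|\le a^{1-\epsilon}$,*

$$\Pr(\omega_1,\dots,\omega_k\in F\mid\Sigma_a=s)=(1+o(1))\Pr(\omega_1\in F)^k+O\bigl(e^{-c\log^2a}\bigr).$$

*Proof.* Tilt the law of $\xi$ by $e^{\lambda\cdot\xi}$ so that its mean becomes $s/a$. Then $|\lambda|\le Ca^{-\epsilon}$. Writing $\Pr_\lambda$ for the tilted law,

$$\frac{\Pr(\Sigma_{a-k}=s-\zeta)}{\Pr(\Sigma_a=s)}=\frac{e^{\lambda\cdot\zeta}}{(Ee^{\lambda\cdot\xi})^k}\,\frac{\Pr_\lambda(\Sigma_{a-k}=s-\zeta)}{\Pr_\lambda(\Sigma_a=s)} .$$

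The tilted laws have uniformly bounded third moments and are uniformly aperiodic, so the local limit theorem holds uniformly for them. The ratio is therefore $1+o(1)$ for $|\zeta|\le\log^2a$, and at most $Ce^{|\lambda||\zeta|}$ for all $\zeta$. Evaluate it at $\zeta=\Sigma_k$ and integrate over $\{\omega_1,\dots,\omega_k\in F\}$. The exponential moment bounds the contribution of $|\Sigma_k|>\log^2a$. $\square$

5.2. *Excursions.* An *excursion* is a tree with law $\mathsf P$, shifted so that its root has label 1, in which the descendants of vertices labeled 0 are erased. Let $B$ be its number of vertices labeled 0, and $M$ its number of vertices with positive labels. The pair $(B,M)$ satisfies the assumptions of Section 5.1, as it charges $(0,1)$, $(1,1)$ and $(0,2)$.

The mean number $G_k$ of vertices with label $k\ge1$ is the bounded solution of $G_k=\mathbb 1_{\{k=1\}}+\rho(AG)_k$ with $G_0=0$. Hence $G_k=x^k/\rho$, and

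$$EB=x,\qquad EM=\frac{x}{\rho(1-x)}. \tag{15}$$

Let $p_k$ be the probability that an excursion reaches label $k$. Grafting independent trees back onto the vertices labeled 0 gives

$$\psi(k-1)=p_k+E\bigl[\mathbb 1_{\{k\text{ not reached}\}}\bigl(1-(1-\psi(k))^B\bigr)\bigr]=p_k+(x+o(1))\,\psi(k).$$

By (5),

$$p_k\le Cx^k,\qquad p_k\sim(1-x)(1-x^2)^2x^{k-1}\quad(k\to\infty). \tag{16}$$

5.3. *The two tails.* Let $j_*$ be the smallest label carrying the largest number of corners. Put $j_\pm=j_*\pm\lfloor0.35\,\kappa^{-1}\log n\rfloor$ and $J=[j_-,j_+]$. The *frame* of a decorated tree consists of:

- the integer $j_*$;
- the counts $e_{jk}$ with $j\in J$ or $k\in J$;
- the numbers $M_+$ and $M_-$ of tree vertices with labels above and below $J$.

Write $a_\pm=e_{j_\pm,\,j_\pm\pm1}$ and $b_\pm=e_{j_\pm\pm1,\,j_\pm}$.

Call a frame *good* if $0\in J$ and it is the frame of some decorated tree with $\Delta<n^{0.63}$. For each good frame, fix one such tree and a value of $\tau$ that realizes this bound. This defines $\tau_n$ on good frames, and we set $\tau_n=0$ otherwise. The frame determines $\sum_{j\le j_*}h_j$, so any other such choice changes $\tau_n$ by $O(n^{-0.37})$.

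For a good frame we have $j_*=\tau_n+O(1)$. By (7), (9) and (15),

$$a_\pm=t_*\rho\,\phi(j_\pm-\tau_n)\bigl(1+O(n^{-0.02})\bigr)\asymp n^{0.65},\qquad(b_\pm,M_\pm)=a_\pm\,(EB,EM)+O(n^{0.63}). \tag{17}$$

The law $\mathbb P$ is invariant under rerooting at a uniform corner. By Proposition 10, outside an event of probability $\exp(-n^c)$, at most $n^{0.7}$ corners have labels outside $J$. This last property does not depend on the root. Hence the frame is good with probability tending to 1. Moreover, for every event $F$ that is invariant under rerooting,

$$\mathbb P(F)\le2\,\mathbb P(F,\ \text{the frame is good})+C\exp(-n^c). \tag{18}$$

**Lemma 12.** *Condition on a good frame. The counts $e_{jk}$ above and below $J$ then have a density $1+o(1)$, uniformly, with respect to those of two independent forests. These forests consist of $a_\pm$ independent excursions conditioned on $\sum(B,M)=(b_\pm,M_\pm)$, placed above $j_+$ and, after reflection, below $j_-$.*

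*Proof.* Since $0\in J$, formula (3) for trees is a product of three factors. One depends only on the frame. By (3) for forests, the other two count the sequences of $a_\pm$ excursions with the given counts. All sequences of excursions with the same $(a,b,M)$ have the same probability. Also, since $M_\pm=o(n)$, the counts outside $J$ do not affect $j_*$. It remains to show that the number of admissible permutations depends on the counts outside $J$ only through a factor $1+o(1)$.

Let $W_i$ be the number of label-preserving permutations with odd cycles of the vertices with labels in $J$, such that the number of points minus the number of cycles is $2i$. Define $W_i'$ in the same way for the other vertices. The number we need is $\sum_iW_{g-i}W_i'$, where $W_0'=1$.

Let $1\le i\le g$. A permutation counted by $W_{i-1}$ has at least $cn$ cycles, spread over $O(\log n)$ levels. So it has at least $cn^3/\log^2n$ triples of cycles with a common label. We merge such a triple, in the spirit of [6, 7]. Write each of the three cycles starting from its least element, concatenate them in decreasing order of these elements, and close the resulting word into a cycle. The new permutation is counted by $W_i$. Given the first letter of the word, the three cycles are recovered by cutting before each left-to-right minimum. So each permutation is obtained at most $n+1$ times, and

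$$W_{i-1}\le\epsilon W_i,\qquad\epsilon=Cn^{-2}\log^2n.$$

By (13) with $(2t)^{-2}=\epsilon$,

$$W_g\le\sum_iW_{g-i}W'_i\le W_g\sum_i\epsilon^iW_i'\le W_g\exp\bigl(\epsilon(M_++M_-)^3/3\bigr).$$

The last exponent is $O(n^{-0.05}\log^2n)$, by (17). $\square$

*Proof of Theorem* 5(a), (b) *and* (d). Fix a good frame, and let $\lambda_k^\pm=Nx^{k\mp\tau_n+3/2}$. We have $t_*\rho\sinh\kappa=n/(4+2\cosh\kappa)$. Hence (7), (16) and (17) give, as $k-j_+\to\infty$,

$$a_+\,p_{k-j_+}\sim32\,t_*\rho\,\sinh^3\kappa\,\sinh^2(\kappa/2)\;x^{k-\tau_n+3/2}=\lambda_k^+ .$$

By (17), Lemma 11 applies to the two forests of Lemma 12. When $\lambda_k^+$ stays in a compact subset of $(0,\infty)$, it shows that the number of upper excursions reaching level $k$ has asymptotically the factorial moments of a Poisson variable with mean $\lambda_k^+$. The lower forest is symmetric. Using monotonicity for the other values of $k$, we obtain, uniformly in $k$ and $k'$,

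$$\mathbb P(\max\ell<k,\ -\min\ell<k'\mid\text{frame})=\exp(-\lambda_k^+-\lambda_{k'}^-)+o(1).$$

The right-hand side, without the error term, is the distribution function of the pair in (b). After an integer shift, these laws form a tight family on $\mathbb Z^2$. This proves (b).

The case $k=1$ of Lemma 11, together with (16), gives

$$\mathbb P(\max\ell\ge k,\ -\min\ell\ge k'\mid\text{frame})\le C\lambda_k^+\lambda^-_{k'}+O(n^{-20}).$$

This remains true when $k\le j_+$ or $-k'\ge j_-$, since the corresponding $\lambda$ then exceeds 1. If $\max\ell-\min\ell+1\ge D$, the event on the left occurs for some $k,k'\ge0$ with $k+k'=D-1$. For these values, $\lambda^+_k\lambda^-_{k'}=N^2x^{D+2}$. Summing over $k$ and applying (18) proves (d), since only $D\le n+1$ matters.

The first part of (a) follows from Proposition 10(ii), because $v_j^\tau=(n-2g)\pi(j-\tau)$. By (d), all labels are $O(\log n)$ with high probability. Since $\pi(\cdot-\tau)$ has mean $\tau$, Proposition 10(ii) also gives $\bar\ell-\tau_n=O(n^{-0.37}\log n)$ with high probability. $\square$

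5.4. *The position of the soliton modulo one.* All solitons have the same value of $\mathcal E$, so the estimates of Section 4 say nothing about $\tau_n$ modulo 1. We determine its law through an exact identity.

**Lemma 13.** *Let $L$ be the sum of the vertex labels of a uniform element of $\mathcal U_{n,g}$. Then $L$ and $L+2$ have the same law modulo $n+2-2g$.*

*Proof.* Fix a residue $s$. Let $\mathcal V$ be the set of maps in $\mathcal U_{n+1,g}$ whose label sum is congruent to $s$. These maps have $n+2-2g$ vertices, so $\mathcal V$ is stable under rerooting followed by a shift of the labels.

The *type* of a map is the pair $(\alpha,\beta)$ of labels of the corners just before and just after the root corner. Let $y_\pm$ count the maps of $\mathcal V$ rooted at a leaf whose neighbor has label $\pm1$. Let $x_{\alpha,\beta}$ count the maps of $\mathcal V$ of type $(\alpha,\beta)$ that are not rooted at a leaf. Moving the root to the next corner is a bijection from $\{\beta=1\}$ to $\{\alpha=-1\}$. Therefore

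$$y_++x_{1,1}+x_{0,1}+x_{-1,1}=y_-+x_{-1,0}+x_{-1,-1}+x_{-1,1}.$$

Suppose that the root is not a leaf and that $|\alpha-\beta|\le1$. Draw the diagonal that cuts off the root corner. This creates a triangle bounded by three distinct edges, each of which also borders the other face. Erase the edge that precedes the root corner, and reroot at the corner of the triangle opposite to that edge. We obtain a labeled one-face map with the same vertices, and of type $(-\beta,\alpha-\beta)$. This operation has order three, so it is a bijection.

It follows that $x_{1,1}=x_{-1,0}$ and $x_{0,1}=x_{-1,-1}$, whence $y_+=y_-$. Removing the root leaf shows that $y_+$ counts the elements of $\mathcal U_{n,g}$ with $L-1\equiv s$, and that $y_-$ counts those with $L+1\equiv s$. $\square$

*Proof of Theorem* 5(c). By Lemma 13, $E\exp(2i\pi kL/(n+2-2g))=0$ for each fixed integer $k\ne0$ and all large $n$. By (d), $L/(n+2-2g)$ differs from the mean label by $o(1)$ in probability. So the mean label is asymptotically uniform modulo 1. Its class modulo 1 is unchanged when an integer is added to all labels, so this holds under $\mathbb P$ by Proposition 4. We conclude by (a). $\square$

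## 6. The diameter.

*Upper bound.* If $\operatorname{diam}Q_n\ge D$, then at least one choice of $\mathfrak r$ gives $\mathscr R_n\ge D$. By Theorem 5(d),

$$\Pr(\operatorname{diam}Q_n\ge D)\le(n+2)\Pr(\mathscr R_n\ge D)\le CDn^3x^D+Cn^{-8}.$$

For $D=\lceil\kappa^{-1}(3\log n+\log\log n)+K\rceil$, this is at most $Cx^K+o(1)$.

*Positive trees.* Call a labeled tree *positive* if its root has exactly one child and all its other vertices have positive labels. Let $p_k^+$ be the probability under $\mathsf P$ that the tree is positive and reaches label $k$.

**Lemma 14.** *For all $k\ge1$, we have $p_k^+\ge cx^k$.*

*Proof.* For $1\le j<k$, let $\omega_j$ be the probability that a tree with law $\mathsf P$ started from label $j$ has all its labels in $[1,k-1]$. Then $\omega_j\ge\max(1/R,\,1-\psi(j)-\psi(k-j))$. By (5), $\sum_j\log(1/\omega_j)\le C$.

We count only the positive trees that have a unique vertex with label $k$, this vertex being a leaf. Let $0,j_1=1,j_2,\dots,j_m=k$ be the labels along its ancestral line. Each inner vertex of this line carries one tree on each side. By (4), the trees with this ancestral line have total probability $R^{-3}\rho^m\prod_{i<m}\omega_{j_i}^2$.

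Consider the walk started from 1 whose steps $+1,0,-1$ have probabilities $\rho/x,\rho,\rho x$. The path $(j_1,\dots,j_m)$ has probability $\rho^{m-1}x^{1-k}$ for this walk. Hence

$$p_k^+\ge cx^k\,E\Bigl[\prod_{i<m}\omega_{j_i}^2\ ;\ \text{the walk hits }k\text{ before }0\Bigr],$$

where $m$ is now the hitting time of $k$. The walk has positive drift. It avoids 0 with probability at least $c$, and visits each level at most $C$ times on average. Jensen's inequality bounds the expectation below by a constant. $\square$

*The core.* Take a uniform element of $\mathcal U_{n,g}$ and delete its leaves repeatedly. What remains is its *core*, a labeled one-face map with $n_0\ge2g$ edges and $a=2n_0\asymp n$ corners. Each corner of the core carries a labeled tree, whose labels we measure relative to its root. Let $\Sigma_a$ be the total number of edges of $a$ independent trees with law $\mathsf P$. Counting maps with a marked corner of the core gives, for every $n'$,

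$$z^{n'}\#\mathcal U_{n',g}=\sum_{\text{rooted labeled cores}}\frac{2n'}{a}\,z^{n_0}R^a\,\Pr(\Sigma_a=n'-n_0). \tag{19}$$

Given the core, rooted at a uniform corner, the trees are independent with law $\mathsf P$, conditioned on $\Sigma_a=n-n_0$.

Suppose that a core satisfies $|n-n_0-E\Sigma_a|>n^{0.8}$. Bernstein's and Markov's inequalities give

$$\Pr(\Sigma_a=n-n_0)\le Ce^{-cn^{0.6}}\Pr(\Sigma_a\le2E\Sigma_a).$$

By (19), such cores contribute at most $Ce^{-cn^{0.6}}\sum_{n'\le Cn}z^{n'}\#\mathcal U_{n',g}$ to $z^n\#\mathcal U_{n,g}$. By Proposition 10(i) and Lemma 9, their total probability tends to 0.

For all other cores, Lemma 11 applies. Let $k=\lfloor\kappa^{-1}\log n\rfloor-K$, so that $ap_k^+\ge cx^{-K}$ by Lemma 14. The first two moments given by Lemma 11, with Chebyshev's inequality, show that with probability at least $1-Cx^K-o(1)$ both of the following hold:

- at least $cn$ corners of the core carry a positive tree;
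- at least two of these trees reach label $k$.

*Lower bound.* Consider a positive tree attached at a core vertex $w$. In the contour, its non-root corners form an interval with labels larger than $\ell(w)$, lying between two corners of $w$. The successor of a corner in this interval is either in the interval or at $w$. Labels change by at most 1 along the contour, so no other corner has its successor in the interval, apart from those of the interval itself.

By Proposition 3, the non-root vertices of the tree are therefore adjacent in $Q_n$ only to each other and to $w$. Moreover, replacing the tree by another positive tree does not change the distances between the other vertices. A vertex with relative label $k$ in the tree is at distance at least $k$ from $w$. So, if $w_1,w_2$ are the attachment vertices of the two positive trees reaching the highest relative labels, with ties broken at random, then on the event above

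$$\operatorname{diam}Q_n\ge2k+d(w_1,w_2). \tag{20}$$

Now condition on everything except the arrangement of the positive trees among the corners that carry one. This arrangement is uniform, and the distances between core vertices do not depend on it. Hence $w_1,w_2$ are the vertices of two distinct corners chosen uniformly among at least $cn$.

To each of these corners, associate the child of the root of its positive tree. These are distinct vertices of $Q_n$, each adjacent to the corresponding attachment vertex. Therefore, on the event above, the conditional probability that $d(w_1,w_2)\le k$ is at most $Cn^{-2}$ times the number of pairs of vertices of $Q_n$ at distance at most $k+2$. Taking expectations and using (20),

$$\Pr(\operatorname{diam}Q_n\le3k)\le Cx^K+C\Pr\bigl(d(\mathfrak r,\mathfrak r')\le k+2\bigr)+o(1).$$

By Theorem 1(ii), the upper limit of the right-hand side as $n\to\infty$ tends to 0 as $K\to\infty$. This completes the proof of Theorem 2. $\square$
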